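\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts, amsmath, amssymb, enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\bfx{{\mathbf x}} \def\bfy{{\mathbf y}}
\def\dbC{{\mathbb C}} \def\dbF{{\mathbb F}} \def\dbQ{{\mathbb Q}}
\def\dbR{{\mathbb R}} \def\dbZ{{\mathbb Z}}
\def\eps{\varepsilon}
\def\le{\leqslant} \def\ge{\geqslant}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[Forms of odd degree]{Exponential lower bounds in the theorems of Birch
and Schmidt on forms of odd degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a prime $p$. We prove that for every sufficiently large $d$, odd or even,
there is a form of degree $d$ with integral coefficients, in $\exp(d^{1-o(1)})$
variables, having no non-trivial $p$-adic zero. The number of variables required
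in the theorems of Birch and Schmidt on forms of odd degree is therefore not
polynomial in the degree. We obtain purely exponential lower bounds for systems
of forms, and for the exponent governing the least solution of a diophantine
inequality. It follows also that no finitely generated field of characteristic
zero is oddly $C_i$ for any $i$.
\end{abstract}
\maketitle

\section{Introduction}
Birch \cite{Bir1957} proved that rational forms of odd degree in sufficiently
many variables have a common non-trivial integral zero. Schmidt \cite{Sch1980}
proved the corresponding theorem for inequalities, in which the coefficients are
real and the forms are required to be small. How many variables do these
theorems really need? When $\dbZ$ is replaced by $\dbF_q[t]$, Spencer and Wooley
\cite{SW2012} showed that $d^2+1$ variables suffice for a form of degree $d$.
They obtained essentially sharp bounds for the least solution, and hoped that
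their results might indicate what to expect over $\dbZ$. Such an expectation is
consistent with the established lower bounds for odd degree known to us, all of
which are polynomial in $d$. In this paper we show that the integers behave
quite differently. The number of variables must grow almost exponentially with
the degree, and the obstruction is already present at the prime $2$.

We first fix some notation. A {\it form} is a homogeneous polynomial, and a zero
is {\it non-trivial} if some coordinate is non-zero. A form, or a system of
forms, is {\it anisotropic} over a field if it has no non-trivial zero there. We
write $|\bfx|=\max_i|x_i|$, and use $[\theta]$ and $\|\theta\|$ for the integer
part of $\theta$ and its distance to the nearest integer.

Our main result is proved in section 5.

\begin{theorem}\label{thm:main}
Let $p$ be a prime and let $\eps>0$. For every natural number $d$ that is
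sufficiently large in terms of $p$ and $\eps$, there is a form
$F\in\dbZ[x_1,\ldots,x_s]$ of degree $d$, with
\begin{equation}\label{1.1}
s>\exp\Bigl(\frac{d}{(\log d)(\log\log d)^{1+\eps}}\Bigr),
\end{equation}
which is anisotropic over $\dbQ_p$. In particular, one has $|F(\bfx)|\ge 1$ for
every non-zero $\bfx\in\dbZ^s$.
\end{theorem}

When $d$ is odd, this gives a lower bound for the number of variables in both
Birch's theorem and Schmidt's theorem. It also bears on Artin's conjecture that
$r$ forms of degree $d$ over $\dbQ_p$, in more than $rd^2$ variables, have a
common non-trivial zero. Terjanian \cite{Ter1966} refuted the conjecture with a
quartic form, and Arkhipov and Karatsuba \cite{AK1981} showed that no power of
$d$ can replace $d^2$. Their method was refined by Lewis and Montgomery
\cite{LM1983} and by Brownawell \cite{Bro1984}, who obtained (\ref{1.1}) for
infinitely many $d$. The degrees in these examples are even and divisible by
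$p-1$. Whether there is any counterexample of odd degree is Question 1 in
Heath-Brown's survey \cite{HB2010}.

We know of two contributions to that question. Li has found three cubic forms in
$28$ variables that are anisotropic over $\dbQ_2$ (see \cite[\S1]{DW2026}).
Repeated substitution turns this example into single forms of certain odd
degrees, but the number of variables is then only a fixed power of $d$. Also,
the preprint \cite{Var2018} announces counterexamples in certain odd degrees
divisible by $(p-1)/2$, for primes $p>3$ with $p\equiv 3\pmod 4$. We have not
verified its argument and do not use it. Theorem \ref{thm:main} gives the bound
of Lewis, Montgomery and Brownawell at every prime and in every large degree,
prime degrees included.

For systems of forms the logarithmic factors can be removed. The next result is
the case $p=2$ of Theorem \ref{thm:systems} below.

\begin{theorem}\label{thm:two}
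For every $d\ge 252$, there is a system of at most $d/10$ forms of degree $d$,
with integral coefficients and in $2^{[d/252]}$ variables, which is anisotropic
over $\dbQ_2$.
\end{theorem}

The published upper bounds remain much larger. Wooley \cite{Woo1998a}, refining
work of Brauer \cite{Bra1945}, showed that $r$ forms of degree $d$ over $\dbQ_p$
in more than $(rd^2)^{2^{d-1}}$ variables have a non-trivial zero. For Birch's
theorem there are explicit bounds of recursive type \cite{Woo1998b}. Lampert,
Snowden and Ziegler \cite{LSZ2025} have shown that, for fixed degree, a number of
variables polynomial in $r$ suffices, and for cubic forms Dietmann and Wooley
\cite{DW2026} need only $30r^2+1$. Theorem \ref{thm:two} shows that no bound can
be polynomial in $r$ and $d$ together.

We consider next the size of the least solution. For a form of degree $d$ over
$\dbF_q((1/t))$ in $s>d^2$ variables, with coefficients of magnitude at most a
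large number $H$, Spencer and Wooley \cite[Theorem 1.1]{SW2012} find a
non-trivial solution of the basic inequality having magnitude at most
$H^{d/(s-d^2)}$. Over $\dbZ$, and for odd $d$, Schmidt's theorem gives a solution
with $|\bfx|\ll H^\eta$, where $\eta\to 0$ as $s\to\infty$. The following
consequence of Theorem \ref{thm:size} shows that the exponent $\eta$ must exceed
its function field counterpart by a factor exponential in $d$.

\begin{theorem}\label{thm:least}
Let $d$ be sufficiently large, and let $s\ge 2^{d/250}$. Then there are
arbitrarily large numbers $H$, and forms $F\in\dbZ[x_1,\ldots,x_s]$ of degree $d$
with coefficients of absolute value at most $H$, such that every non-trivial
integral solution of $|F(\bfx)|<1$ satisfies
$$|\bfx|>H^{2^{d/300}/s}.$$
\end{theorem}

The examples of even degree are built from power sums $x_1^m+\ldots+x_n^m$ with
$m$ even and divisible by $p-1$. If enough of these vanish, then $p$-adic
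interpolation shows that the number of unit coordinates of $\bfx$ is divisible by
a high power of $p$. This number is positive and at most $n$, so $n$ must be
large. No symmetric form of odd degree can be used in this way, since it vanishes
at $(1,-1,0,\ldots,0)$. We break the symmetry by attaching integral weights to
the terms $x_i^m$. The weights depend on $\bfx$ modulo $p$, and the weight of the
first unit coordinate exceeds the sum of the others in ordinary absolute value.
This dominance takes over the role of positivity. The key point is that such
weights can be computed, to sufficient $p$-adic precision, by polynomials of
degree $O(\log n)$.

The interpolation argument, the pairing of forms to equalise degrees, and the
final iteration all follow the pattern of \cite{AK1981}, \cite{Bro1984} and
\cite{LM1983}. To construct the weights we borrow two devices from complexity
theory: the linear forms of small bias of Alon, Goldreich, H\aa stad and Peralta
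\cite{AGHP1992}, and the modulus-amplifying polynomials of Toda \cite{Tod1991}
and of Beigel and Tarui \cite{BT1994}. We prove everything that we need from
these sources.

\section{Anisotropic forms}
Throughout sections 2 to 5, the letter $p$ denotes a prime, and $\ord$ is the
valuation on $\dbQ_p$ with $\ord p=1$. All forms have integral coefficients, and
anisotropic means anisotropic over $\dbQ_p$. A vector in $\dbZ_p^n$ is {\it
primitive} if one of its coordinates is a unit. By homogeneity, a system of forms
is anisotropic if it has no primitive zero.

In this section we record two standard constructions.

\begin{lemma}\label{lem:norm}
For each natural number $e$, there is an anisotropic form of degree $e$ in $e^2$
variables.
\end{lemma}

\begin{proof}
Let $\Psi\in\dbZ[y_1,\ldots,y_e]$ be a form of degree $e$ whose reduction modulo
$p$ is a norm form of $\dbF_{p^e}$ over $\dbF_p$. For non-zero
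$\bfy\in\dbQ_p^e$, one has $\ord\Psi(\bfy)=e\min_i\ord y_i$. Hence the non-zero
terms of
$$\Psi(\bfy_0)+p\Psi(\bfy_1)+\ldots+p^{e-1}\Psi(\bfy_{e-1})$$
have valuations that are distinct modulo $e$, and the sum vanishes only when
every $\bfy_j$ does.
\end{proof}

Let $\delta(s)$ be the least natural number such that, for every
$d\ge\delta(s)$, there is an anisotropic form of degree $d$ in $s$ variables.
Setting a variable equal to zero preserves anisotropy. Thus $\delta$ is
non-decreasing, and Lemma \ref{lem:norm} gives
\begin{equation}\label{2.1}
\delta(s)\le\min\{s,2\sqrt{s}\}.
\end{equation}

\begin{lemma}\label{lem:subst}
Suppose that for every $\Delta\ge 11r$ there is an anisotropic system of $r$
forms of degree $\Delta$ in $s$ variables. Then $\delta(s)\le 34r\delta(r)$.
\end{lemma}

\begin{proof}
Put $e=\delta(r)$, so that $e\le r$, and let $d\ge 34re$. Then
$$d-11r(2e+1)\ge re\ge e^2.$$
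We may therefore write the left hand side as $ce+b$ with $0\le b<e\le c$, and
this equals $(c-b)e+b(e+1)$. It follows that $d=e\Delta+(e+1)\Delta'$ for some
integers $\Delta,\Delta'\ge 11r$.

Let $\Phi_1,\ldots,\Phi_r$ and $\Phi_1',\ldots,\Phi_r'$ be anisotropic systems
in $x_1,\ldots,x_s$, of degrees $\Delta$ and $\Delta'$ respectively. Let $\Psi$
and $\Psi'$ be anisotropic forms in $r$ variables, of degrees $e$ and $e+1$
respectively. Then
$$\Psi(\Phi_1,\ldots,\Phi_r)\,\Psi'(\Phi_1',\ldots,\Phi_r')$$
is a form of degree $d$, and neither factor has a non-trivial zero in
$\dbQ_p^s$.
\end{proof}

\section{Selecting a coordinate}
In this section and the next we fix a natural number $h$, and put
\begin{equation}\label{3.1}
n=p^h,\qquad q=n^2,\qquad k=38h,\qquad M=(p+1)k.
\end{equation}
Let $\bfx\in\dbZ_p^n$ be primitive. Write $I=I(\bfx)$ for the set of indices $i$
for which $x_i$ is a unit, and $\iota$ for the least element of $I$. With bars
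denoting reduction modulo $p$, define
$$P_i(T)=\sum_{1\le l<i}\overline{x}_lT^l\in\dbF_p[T]\quad(1\le i\le n).$$
Our weights are the non-negative integers
$$g_i=g_i(\bfx)=\text{card}\,\{t\in\dbF_q:P_i(t)=0\}.$$

\begin{lemma}\label{lem:weights}
For every primitive $\bfx\in\dbZ_p^n$, one has
$$g_\iota=q\qquad\text{and}\qquad\sum_{i\in I\setminus\{\iota\}}g_i<q/2.$$
\end{lemma}

\begin{proof}
The polynomial $P_\iota$ is zero. When $i>\iota$, the polynomial $P_i$ is
non-zero and has degree at most $i-1$, so that $g_i\le i-1$. The sum in question
is therefore at most $n(n-1)/2$.
\end{proof}

For each natural number $m$, we put
\begin{equation}\label{3.2}
G_m(\bfx)=\sum_{i\in I}g_i(\bfx)x_i^m.
\end{equation}
This function is not a polynomial in $\bfx$, but a fixed multiple of it is well
approximated by a form.

\begin{lemma}\label{lem:forms}
For every integer $m\ge M$, there is a form $F_m\in\dbZ[x_1,\ldots,x_n]$ of
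degree $m$ such that, for every primitive $\bfx\in\dbZ_p^n$,
\begin{equation}\label{3.3}
F_m(\bfx)\equiv(p-1)q\,G_m(\bfx)\pmod{p^k}.
\end{equation}
\end{lemma}

\begin{proof}
Let $S(z)\in\dbZ[z]$ be obtained from the power series $(1-z^{p-1})^{-k}$ by
deleting all terms of degree $k$ or more, and put
$$E(z)=(1-z^{p-1})^kS(z).$$
Then $\deg E<pk$. In $\dbZ[z]$, the polynomial $E(z)$ is divisible by
$(1-z^{p-1})^k$, and $E(z)-1$ is divisible by $z^k$. Hence, for $z\in\dbZ_p$,
\begin{equation}\label{3.4}
E(z)\equiv
\begin{cases}1\pmod{p^k},&\text{when $p\mid z$},\\
0\pmod{p^k},&\text{when $p\nmid z$}.\end{cases}
\end{equation}

Let $\Tr$ be the trace from $\dbF_q$ to $\dbF_p$. For $a,t\in\dbF_q$ and
$1\le l\le n$, choose an integer $c_l(a,t)$ representing $\Tr(at^l)$, and define
the linear forms
$$L_{i,a,t}(\bfx)=\sum_{1\le l<i}c_l(a,t)x_l\quad(1\le i\le n).$$
For $\bfx\in\dbZ_p^n$, the reduction of $L_{i,a,t}(\bfx)$ modulo $p$ is
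$\Tr(aP_i(t))$. Now put
\begin{equation}\label{3.5}
F_m(\bfx)=\sum_{i=1}^n\ \sum_{a,t\in\dbF_q}
x_i^m\Bigl(pE\bigl(L_{i,a,t}(\bfx)/x_i\bigr)-1\Bigr).
\end{equation}
Since $m-\deg E>k$, each term with index $i$ is a homogeneous polynomial of
degree $m$, with integral coefficients, which is divisible by $x_i^k$.

Let $\bfx\in\dbZ_p^n$ be primitive. The terms with $i\notin I$ vanish modulo
$p^k$. When $i\in I$, it follows from (\ref{3.4}) that the factor multiplying
$x_i^m$ in (\ref{3.5}) is congruent modulo $p^k$ to $p-1$ if $\Tr(aP_i(t))=0$,
and to $-1$ otherwise. We sum first over $a$. If $P_i(t)=0$, we obtain $(p-1)q$.
If $P_i(t)\ne 0$, then the trace vanishes for exactly $q/p$ values of $a$, and we
obtain $0$. Summing over $t$, we see that the terms with index $i$ contribute
$(p-1)qg_ix_i^m$ modulo $p^k$. This proves (\ref{3.3}).

Finally, taking $\bfx=(1,0,\ldots,0)$ in (\ref{3.3}) gives
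$F_m(\bfx)\equiv(p-1)p^{4h}\pmod{p^k}$, so that $F_m$ is not the zero polynomial.
\end{proof}

\section{Systems of forms via $p$-adic interpolation}
We now show that, at any given primitive point, most of the forms $F_m$ do not
vanish. Let $N$ be the number of roots of unity in $\dbQ_p$, so that $N=p-1$ when
$p$ is odd and $N=2$ when $p=2$. Put
$$W=12h.$$
Fix a primitive vector $\bfx\in\dbZ_p^n$. For $i\in I$ we may write
$$x_i=\omega_i\exp(\lambda_i),$$
where $\omega_i^N=1$, and where $\lambda_i\in p\dbZ_p$ when $p$ is odd and
$\lambda_i\in 4\dbZ_2$ when $p=2$. Define the $p$-adic integers
$$\phi_j=\sum_{i\in I}g_i\omega_i^j\quad(0\le j<N).$$
The next lemma converts the archimedean dominance of $g_\iota$ into $p$-adic
information.

\begin{lemma}\label{lem:res}
The numbers $\phi_j$ are non-zero, and
$$\sum_{j=0}^{N-1}\ord\phi_j<3hN.$$
\end{lemma}

\begin{proof}
Let $\xi$ generate the group of roots of unity in $\dbQ_p$, and write
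$\omega_i=\xi^{b_i}$ with $0\le b_i<N$. The polynomial
$Q(z)=\sum_{i\in I}g_iz^{b_i}$ lies in $\dbZ[z]$, and $Q(\xi^j)=\phi_j$. The
resultant $\rho$ of $z^N-1$ and $Q(z)$ is a rational integer. Computing it first
over $\dbQ_p$ and then over $\dbC$, we find that
$$\rho=\prod_{j=0}^{N-1}\phi_j\qquad\text{and}\qquad
\rho=\prod_{\substack{\zeta\in\dbC\\ \zeta^N=1}}Q(\zeta).$$
By Lemma \ref{lem:weights}, each factor in the second product satisfies
$q/2<|Q(\zeta)|<3q/2$. Since $3q/2<p^{2h+1}\le p^{3h}$, it follows that
$0<|\rho|<p^{3hN}$. Hence $\ord\rho<3hN$, as required.
\end{proof}

\begin{lemma}\label{lem:interp}
Let $0\le j<N$, and let $m_0\ge M$ be an integer with $m_0\equiv j\pmod N$. Then
the number of integers $u$, with $0\le u<W$, for which $F_{m_0+Nu}(\bfx)=0$ is at
most $2\ord\phi_j$.
\end{lemma}

\begin{proof}
Let $u_1,\ldots,u_\kappa$ be these integers, and put $m_\nu=m_0+Nu_\nu$. We may
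suppose that $\kappa\ge 1$. Consider the power series
$$f(z)=\sum_{i\in I}g_i\omega_i^j\exp(\lambda_iz)=\sum_{l=0}^\infty a_lz^l.$$
Since $\ord(l!)\le l/(p-1)$, we have $\ord(\lambda_i^l/l!)\ge l/2$, both for odd
$p$ and for $p=2$. Thus
\begin{equation}\label{4.1}
\ord a_l\ge l/2\quad(l\ge 0).
\end{equation}
In particular, the series converges on $\dbZ_p$. We have $f(0)=\phi_j$, and
$f(m)=G_m(\bfx)$ for every natural number $m\equiv j\pmod N$. From (\ref{3.1})
and (\ref{3.3}), we deduce that
\begin{equation}\label{4.2}
\ord f(m_\nu)\ge k-2h=3W\quad(1\le\nu\le\kappa).
\end{equation}

Put $A(z)=(z-m_1)\cdots(z-m_\kappa)$. As $A$ is monic, for each $l\ge 0$ we may
write
$$z^l=A(z)B_l(z)+C_l(z),$$
with $B_l,C_l\in\dbZ[z]$ and $\deg C_l<\kappa$. Here $B_l=0$ when $l<\kappa$. By
(\ref{4.1}), the series $C(z)=\sum_la_lC_l(z)$ converges coefficientwise to a
polynomial of degree less than $\kappa$. This polynomial satisfies
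$C(m_\nu)=f(m_\nu)$ for each $\nu$, and
$$\phi_j-C(0)=A(0)\sum_{l\ge\kappa}a_lB_l(0).$$
A second appeal to (\ref{4.1}) therefore gives
\begin{equation}\label{4.3}
\ord(\phi_j-C(0))\ge\kappa/2.
\end{equation}

On the other hand, Lagrange's interpolation formula shows that
$$C(0)=\sum_{\nu=1}^\kappa f(m_\nu)\prod_{\mu\ne\nu}\frac{-m_\mu}{m_\nu-m_\mu}.$$
The denominator of the $\nu$-th term is
$N^{\kappa-1}\prod_{\mu\ne\nu}(u_\nu-u_\mu)$. The last product divides
$u_\nu!\,(W-1-u_\nu)!$, which in turn divides $(W-1)!$. Since $\ord N\le 1$ and
$\ord((W-1)!)\le W-1$, the denominator has valuation less than $2W$. By
(\ref{4.2}), we thus have $\ord C(0)>W\ge\kappa$. Together with (\ref{4.3}), this
shows that $\ord\phi_j\ge\kappa/2$.
\end{proof}

\begin{lemma}\label{lem:half}
Let $\mathcal J$ be a set of $NW$ consecutive integers, each at least $M$. Then
$F_m(\bfx)=0$ for fewer than half of the integers $m\in\mathcal J$.
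\end{lemma}

\begin{proof}
Divide $\mathcal J$ into its $N$ residue classes modulo $N$, and apply Lemma
\ref{lem:interp} to each. By Lemma \ref{lem:res}, the total number of integers
$m\in\mathcal J$ with $F_m(\bfx)=0$ is at most
$2\sum_j\ord\phi_j<6hN=NW/2$.
\end{proof}

We can now construct anisotropic systems of any prescribed large degree.

\begin{theorem}\label{thm:systems}
Let $p$ be a prime, and let $h$ and $d$ be natural numbers with $d\ge 126ph$.
Then there is a system of $12ph$ forms of degree $d$, with integral coefficients
and in $p^h$ variables, which is anisotropic over $\dbQ_p$.
\end{theorem}

\begin{proof}
Since $p+1\le 3p/2$ and $N\le p$, we have
$$2M+NW=76(p+1)h+12Nh\le 126ph\le d.$$
Consider the forms of degree $d$ given by
\begin{equation}\label{4.4}
F_m(\bfx)F_{d-m}(\bfx)\quad(M\le m<M+NW).
\end{equation}
In this range, both $m$ and $d-m$ run through $NW$ consecutive integers, each at
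least $M$. Let $\bfx\in\dbZ_p^n$ be primitive. By Lemma \ref{lem:half}, the first
factor in (\ref{4.4}) vanishes for fewer than half of the values of $m$, and the
same is true of the second. Hence one of the products is non-zero, and the system
(\ref{4.4}) is anisotropic. It consists of $NW\le 12ph$ forms, and we repeat one
of them if necessary to obtain the stated number.
\end{proof}

Theorem \ref{thm:two} follows on taking $p=2$ and $h=[d/252]$, since then
$12ph=24h<d/10$.

\section{Single forms}
By Theorem \ref{thm:systems}, the hypothesis of Lemma \ref{lem:subst} holds with
$r=12ph$ and $s=p^h$. For all $p$ and $h$, we therefore have
\begin{equation}\label{5.1}
\delta(p^h)\le 408ph\,\delta(12ph).
\end{equation}
Our main theorem follows by iterating this inequality.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Implicit constants in this proof may depend on $p$. Let $s$ be large, and write
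$$\ell_1=\log s,\quad\ell_2=\log\ell_1,\quad\ell_3=\log\ell_2,\quad
\ell_4=\log\ell_3.$$
Take $h$ to be the least integer with $p^h\ge s$. Since $\delta$ is
non-decreasing, we find from (\ref{5.1}) that
\begin{equation}\label{5.2}
\delta(s)\ll\ell_1\,\delta(r),
\end{equation}
where $r=12ph$ has order of magnitude $\ell_1$. We start from the bound
$\delta(r)\le r$ given by (\ref{2.1}), and apply (\ref{5.2}) four times, each
time using the preceding estimate to bound $\delta(r)$. This gives, in turn,
$$\delta(s)\ll\ell_1^2,\quad\delta(s)\ll\ell_1\ell_2^2,\quad
\delta(s)\ll\ell_1\ell_2\ell_3^2,\quad\delta(s)\ll\ell_1\ell_2\ell_3\ell_4^2.$$
Now let $d$ be large, and take $s$ to be the least integer satisfying
(\ref{1.1}). The last estimate yields
$$\delta(s)\ll d\,(\log\log\log d)^2(\log\log d)^{-\eps}.$$
Thus $\delta(s)\le d$ when $d$ is sufficiently large in terms of $p$ and $\eps$,
and the required form exists.
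\end{proof}

Ax and Kochen \cite{AK1965} proved that, for given $d$ and $r$, Artin's
conjecture fails for at most finitely many primes. Since the constants in
(\ref{5.1}) do not depend on $p$, we can show that there are many exceptional
primes in every large degree.

\begin{theorem}\label{thm:primes}
There is an absolute constant $d_0$ such that the following hold for every
$d\ge d_0$.
\begin{enumerate}[(a)]
\item For every prime $p\le d^{2/3}/1000$, there is a form of degree $d$ in more
than $d^2$ variables which is anisotropic over $\dbQ_p$.
\item For every prime $p\le d/1000$, there is an integer $r\le d$, and a system
of $r$ forms of degree $d$ in more than $rd^2$ variables, which is anisotropic
over $\dbQ_p$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $Y=d^{2/3}$ in case (a), and $Y=d$ in case (b). Let $h=[Y/(250p)]$ and
$r=12ph$, so that $h\ge 4$ and $r\le Y/20$. We claim that $p^h>Y^3$ when $Y$ is
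large. Since $Y<250p(h+1)$, it suffices to check that
$$p^{h-3}\ge(250(h+1))^3.$$
This holds for all $p$ when $h\ge h_0$, for a suitable absolute constant $h_0$.
When $4\le h<h_0$, we have $p>Y/(250h_0)$, and the inequality holds once $Y$ is
large enough. This proves the claim.

In case (a), it follows from (\ref{2.1}) and (\ref{5.1}) that
$$\delta(p^h)\le 68r^{3/2}\le 68(Y/20)^{3/2}<d.$$
Hence there is an anisotropic form of degree $d$ in $p^h>d^2$ variables. In case
(b) we have $d\ge 250ph$, so Theorem \ref{thm:systems} supplies an anisotropic
system of $r$ forms of degree $d$ in $p^h>d^3\ge rd^2$ variables.
\end{proof}

\section{Oddly $C_i$-fields}
Following \cite[\S5]{SW2012}, we call a field $K$ {\it oddly $C_i$} if, for every
odd $d$, each form of degree $d$ over $K$ in more than $d^i$ variables has a
non-trivial zero over $K$. The field $\dbR$ is oddly $C_0$. Birch's theorem,
which holds over every number field, suggests asking whether $\dbQ$ is oddly
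$C_i$ for some $i$. The answer is negative.

\begin{theorem}\label{thm:fields}
Let $K$ be a subfield of $\dbQ_p$ for some prime $p$, or a finitely generated
field of characteristic zero, and let $\eps>0$. Then for every $d$ that is
sufficiently large in terms of $K$ and $\eps$, there is a form of degree $d$
which is anisotropic over $K$, and whose number of variables satisfies
(\ref{1.1}). In particular, the field $K$ is not oddly $C_i$ for any $i$.
\end{theorem}

\begin{proof}
Cassels \cite{Cas1976} proved that every finitely generated field of
characteristic zero embeds in $\dbQ_p$ for infinitely many primes $p$. In either
case, therefore, we may regard $K$ as a subfield of some $\dbQ_p$. The form
supplied by Theorem \ref{thm:main} has integral coefficients and is anisotropic
over $\dbQ_p$, and so it is anisotropic over $K$. The final assertion follows on
taking $d$ large and odd.
\end{proof}

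Spencer and Wooley \cite[Theorem 5.1]{SW2012} extend their results on
inequalities to forms of odd degree over $K((1/t))$, under the hypothesis that
$K$ is oddly $C_i$. For the fields of Theorem \ref{thm:fields}, the conclusion
fails along with the hypothesis. Indeed, let $F$ be anisotropic over $K$ of
degree $d$, and let $\bfx\in K[t]^s$ be non-zero. On considering leading
coefficients, one sees that $F(\bfx)$ is a non-zero polynomial of degree
$d\max_i\deg x_i$. It therefore has magnitude at least $1$.

\section{Small solutions and distribution modulo $1$}
When only solutions of bounded size are of interest, a system can be combined
into one form without raising the degree. This allows us to retain the purely
exponential bound of Theorem \ref{thm:two}.

\begin{theorem}\label{thm:size}
Let $d$ be sufficiently large, let $s$ be a natural number, and put
$$\sigma=\max\{d^2,\,2^{-d/300}s\}.$$
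Then for every integer $X$ that is sufficiently large in terms of $d$ and $s$,
there are forms $F\in\dbZ[x_1,\ldots,x_s]$ and $F^*\in\dbQ[x_1,\ldots,x_s]$ of
degree $d$ with the following properties:
\begin{enumerate}[(a)]
\item the coefficients of $F$ have absolute value at most $X^\sigma$, and
\item whenever $\bfx\in\dbZ^s$ and $0<|\bfx|\le X$, one has $|F(\bfx)|\ge 1$ and
$\|F^*(\bfx)\|\ge X^{-\sigma}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $h=[d/252]$ and $n=2^h$. Take $\lceil s/n\rceil$ copies, in disjoint sets of
variables, of the system given by Theorem \ref{thm:systems} with $p=2$, and set
all but $s$ of the variables equal to zero. We obtain homogeneous polynomials
$\Phi_0,\ldots,\Phi_{r-1}\in\dbZ[x_1,\ldots,x_s]$, each of degree $d$ or
identically zero, having no common non-trivial integral zero. Here
$r=24h\lceil s/n\rceil$. Since $24h<d/10$ and $d$ is large, we have
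\begin{equation}\label{7.1}
2dr\le d^2\max\{1,s/n\}\le\sigma.
\end{equation}
Let $C$ be a natural number which, for each $j$, is at least the sum of the
absolute values of the coefficients of $\Phi_j$. Put $B=2CX^d$, and define
$$F=\sum_{j=0}^{r-1}B^j\Phi_j\qquad\text{and}\qquad F^*=B^{-r-1}F.$$
As $r\ge 2$, it follows from (\ref{7.1}) that $B^{r+1}\le X^{2dr}\le X^\sigma$
when $X$ is large. The coefficients of $F$ have absolute value at most
$2CB^{r-1}\le B^r$, and this proves (a).

Suppose that $\bfx\in\dbZ^s$ and $0<|\bfx|\le X$. Then $|\Phi_j(\bfx)|\le B/2$
for every $j$, whence $|F(\bfx)|\le B^r$. Let $j$ be the least index with
$\Phi_j(\bfx)\ne 0$. Then
$$B^{-j}F(\bfx)\equiv\Phi_j(\bfx)\not\equiv 0\pmod B,$$
so that $F(\bfx)$ is a non-zero integer. Consequently
$$X^{-\sigma}\le B^{-r-1}\le|F^*(\bfx)|\le B^{-1}\le 1/2,$$
and (b) follows.
\end{proof}

When $s\ge 2^{d/250}$ and $d$ is large, we have $\sigma=2^{-d/300}s$, and Theorem
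\ref{thm:least} follows on taking $H=X^\sigma$. The assertion concerning $F^*$
may be compared with \cite[Theorem 6.1]{SW2012}, which provides the exponent
$s/d$ for the distribution modulo $\dbF_q[t]$ of a form of degree $d$ in $s$
variables. Over the integers, for $s$ in the above range, no exponent exceeding
$2^{-d/300}s$ is valid for all forms of degree $d$, even when $d$ is odd.

\end{document}
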